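\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Acal}{\mathcal{A}}
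\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Atwo}{\mathsf{A}_2}
\newcommand{\dR}{\mathrm{dR}}

\title{Exceptional periods in families of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Acal$ be a one-parameter family of abelian surfaces whose generic member has endomorphism ring $\Z$, and let $\omega$ be a non-zero relative de Rham class, both defined over $\Qbar$. We prove that, outside a finite set of algebraic parameters, the integral of $\omega$ along every non-zero cycle is transcendental. The cycles may have coefficients in any given number field. The exceptional parameters lie on Humbert surfaces, which meet the base in a dense set, so the statement is not an instance of the Zilber--Pink conjecture for the Siegel threefold. We apply the result to the reduction of hyperelliptic integrals to elliptic integrals.
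\end{abstract}
\maketitle

\section{Introduction}

A problem going back to Siegel asks at which algebraic points a transcendental period function can take algebraic values. For the hypergeometric function of Gauss, Wolfart \cite{Wol88} related these points to abelian varieties with complex multiplication. The question of their finiteness was then answered through a case of the Andr\'e--Oort conjecture by Cohen and W\"ustholz \cite{CW02} and Edixhoven and Yafaev \cite{EY03}.

Consider now an abelian scheme $\Acal\to S$ of relative dimension $g\ge2$ over a curve, with no generic endomorphisms other than the integers, and a relative differential $\omega$, all defined over $\Qbar$. By W\"ustholz's theorem \cite{Wus89}, if $s$ is algebraic and $\int_\gamma\omega_s$ is algebraic for a non-zero integral cycle $\gamma$, then this period vanishes and, unless $\omega_s=0$, the fibre $\Acal_s$ is not simple. For $g\ge3$ the non-simple abelian varieties have codimension at least two in moduli, and the Zilber--Pink conjecture predicts that there are only finitely many such $s$.
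\medskip

The case $g=2$ is different. The Zilber--Pink conjecture for curves in the moduli space $\Atwo$ was proved in part by Daw and Orr \cite{DO21,DO22}, under a degeneration hypothesis, and recently in full over $\Qbar$ in preprints of OpenAI (see \cite{OAIa,OAIb}). It concerns special curves and special points. The non-simple surfaces, on the other hand, form \emph{divisors} of $\Atwo$, namely the Humbert surfaces of square discriminant, and they are dense on every curve of $\Atwo$ \cite{Iza98}. The question is whether, among these infinitely many split fibres, a prescribed differential can have a vanishing period infinitely often. To our knowledge, finiteness was known only for parameters of bounded degree, where it follows from the open image theorem of Cadoret and Tamagawa \cite{CT13}.

We settle this question. Throughout, $\Qbar$ is the algebraic closure of $\Q$ in $\C$.

\begin{thm}\label{thm:periods}
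Let $S$ be a smooth irreducible curve and let $\Acal\to S$ be an abelian scheme of relative dimension $2$, defined over $\Qbar$, whose geometric generic fibre has endomorphism ring $\Z$. Let $\omega$ be a non-zero section of $H^1_{\dR}(\Acal/S)$ and let $k\subset\C$ be a number field. Then there are only finitely many $s\in S(\Qbar)$ such that
\[
\int_\gamma\omega_s\in\Qbar\qquad\text{for some non-zero }\gamma\in H_1(\Acal_s(\C),k).
\]
\end{thm}

In particular, with finitely many exceptions, the four periods of $\omega_s$ are linearly independent over $k$. The point is that the finite set does not depend on $\gamma$.

It would not be enough to assume that the generic fibre is simple. Take a family with quaternionic multiplication over a Shimura curve, an imaginary quadratic subfield $F$ of the quaternion algebra, and a holomorphic eigenform $\omega$ for $F$. Infinitely many fibres are isogenous to the square of an elliptic curve with complex multiplication by $F$. On each of them a non-trivial idempotent of $F\otimes F$ kills $\omega_s$, which therefore has a vanishing period.

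A holomorphic form on an abelian surface is the pull-back of a form on an elliptic curve exactly when it vanishes on an elliptic subgroup. Our result thus shows that, in a family as above, a given integral of genus two reduces to an elliptic integral for only finitely many parameters (see Section \ref{sec:application}). This is a counterpart of the theorem of Masser and Zannier \cite{MZ20} on integration in elementary terms.
\medskip

Theorem \ref{thm:periods} will be deduced from a statement about unlikely intersections in the projectivized Hodge bundle over $\Atwo$, which has dimension four. Let $\Delta\ge1$ be a square-free integer. We call a non-zero holomorphic $1$-form on an abelian surface $A$ a \emph{$\Delta$-eigenform} if it is an eigenvector of some $u\in\End(A)\otimes\Q$ with $u\notin\Q$ and $u^2=\Delta$. The $1$-eigenforms are the pull-backs from elliptic curves. For each $\Delta$, the $\Delta$-eigenforms fill out infinitely many subvarieties of codimension two, which a curve is not expected to meet.

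\begin{thm}\label{thm:eigen}
Let $\Acal\to S$ be as in Theorem \ref{thm:periods}, let $\omega$ be a non-zero relative holomorphic $1$-form defined over $\Qbar$, and let $\Delta\ge1$ be square-free. Then $\omega_s$ is a $\Delta$-eigenform for only finitely many $s\in S(\C)$.
\end{thm}

We use the Zilber--Pink theorem of \cite{OAIb} once, to discard the points lying on special curves. At each remaining point $s$, the ring $\End(\Acal_s)$ is a quadratic order of discriminant $f^2\Delta$. Let $d$ and $h$ be the degree and the height of $s$. Following the strategy of Pila and Zannier \cite{PZ08}, we have to bound $f$ and $h$ by a power of $d$. The period theorem of Masser and W\"ustholz \cite{MW93}, in the sharp form of Gaudron and R\'emond \cite{GR14}, gives $f\ll d^2(1+h)$. We therefore need a bound for $h$ with an exponent of $f$ smaller than one. A comparison of this kind appears in \cite{OAIa}, where a factor with complex multiplication improves the exponent in the period theorem. Here the gain has to come from the height.

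We fix one exceptional point $s_0$ and look at the primes $p$ modulo which $s$ and $s_0$ coincide. There the endomorphisms of the two fibres act on the same abelian surface, and the trace of their product is an integer of size $O(f)$. Such traces at an interior centre are used by Daw, Orr and Papas \cite{DOP25}, in \cite{OAIb}, and by Papas \cite{Pap26}, to produce relations between values of $G$-functions. We use them differently. Since the two endomorphisms have a common eigenform, the trace is known modulo $p$. Apart from a degenerate case, this yields a positive integer of size $O(f)$ divisible by $p$, much as in the bound of Gross and Zagier \cite{GZ85} for the primes dividing a difference of singular moduli. By itself this would only give $h\ll f$, which just fails to be enough. We then show that the traces are equidistributed modulo auxiliary primes $m$ as large as a small power of $h$. Hence many of our integers have a second large prime factor $m$, which forces $p\ll f/m$ and gives the required saving.
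\medskip

Our argument does not allow $\Delta$ to vary (see Remark \ref{rem:delta}), and we leave the following open.

\begin{conj}\label{conj:all}
In Theorem \ref{thm:eigen}, the set of $s$ such that $\omega_s$ is a $\Delta$-eigenform for some $\Delta$ is finite.
\end{conj}

This would give Theorem \ref{thm:periods} with $k=\Qbar$.

\section{Reduction steps}\label{sec:reduction}

Both theorems are unaffected by removing finitely many points from $S$, by finite base change, and by isogenies of $\Acal$. We may thus assume that $S$ is affine, that $\Acal$ is principally polarized, and that $\omega$ vanishes nowhere.

If $\Acal$ is isotrivial, every fibre has endomorphism ring $\Z$. Otherwise the image of $S$ in $\Atwo$ is a Hodge generic curve, because every proper special subvariety of $\Atwo$ parametrizes surfaces with extra endomorphisms. As special subvarieties are defined over $\Qbar$, every $s\in S(\C)$ with $\End(\Acal_s)\neq\Z$ is then algebraic.

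\begin{thm}[{\cite[Theorem 1.3]{OAIb}}]\label{thm:ZP}
An irreducible Hodge generic curve in $\Atwo$ defined over $\Qbar$ has only finitely many points on special subvarieties of dimension at most one.
\end{thm}

After removing these points, we may assume that for every $s$ the algebra $\End(\Acal_s)\otimes\Q$ is $\Q$, $\Q\times\Q$ or a real quadratic field. In each case the Rosati involution is trivial. In the last two cases $\End(\Acal_s)$ is a quadratic order, whose discriminant we write as $D=f^2\Delta$, with $f\ge1$ and $\Delta$ square-free. It contains an element $v\notin\Z$ with $v^2=D$, unique up to sign. The two eigenspaces of $v$ on $H_1(\Acal_s(\C),\R)$ are orthogonal symplectic planes, so $v$ has trace zero.

We recall the following consequence of the analytic subgroup theorem.

\begin{thm}[W\"ustholz; see \cite{Wus89,HW22}]\label{thm:wustholz}
Let $A$ be an abelian variety over $\Qbar$ and let $A_1,\dots,A_r$ be its simple factors, taken up to isogeny and without repetition. The $\Qbar$-vector space spanned by $1$, $2\pi i$ and the periods of the classes in $H^1_{\dR}(A)$ has dimension
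\[
2+\sum_{j=1}^r\frac{4(\dim A_j)^2}{\dim_\Q(\End(A_j)\otimes\Q)}.
\]
\end{thm}

\begin{lemma}
Theorem \ref{thm:eigen} implies Theorem \ref{thm:periods}.
\end{lemma}

\begin{proof}
Suppose that $\int_\gamma\omega_s$ is algebraic, with $\gamma\ne0$. If $\End(\Acal_s)=\Z$, then $1$ and the sixteen entries of a period matrix are linearly independent over $\Qbar$, which is a contradiction. So we have an endomorphism $v$ as above. Decompose $\omega_s=\omega_++\omega_-$ and $\gamma=\gamma_++\gamma_-$ according to the eigenvalues $\pm\sqrt D$ of $v$. In bases of eigenvectors the period matrix consists of two blocks of size $2\times2$. By Theorem \ref{thm:wustholz}, their eight entries and $1$ are linearly independent over $\Qbar$. Hence
\[
\omega_+\otimes\gamma_+=\omega_-\otimes\gamma_-=0,
\]
so both $\omega_s$ and $\gamma$ are eigenvectors of $v$. Since $\gamma$ has coefficients in $k$, we get $\sqrt\Delta\in k$, which leaves finitely many possibilities for $\Delta$.

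If $\omega$ is holomorphic, we conclude by Theorem \ref{thm:eigen}. If not, shrink $S$ so that $\omega_s$ never lies in the space $F^1$ of holomorphic forms. As $F^1$ is Lagrangian, $F^1\cap\omega^\perp$ is a line bundle, which we may assume to be generated by a section $\omega'$. The self-adjoint operator $v$ preserves $F^1$ and $\omega_s^\perp$, so $\omega'_s$ is a $\Delta$-eigenform. We then apply Theorem \ref{thm:eigen} to $\omega'$.
\end{proof}

We now fix the notation for the proof of Theorem \ref{thm:eigen}. We may assume that $\Acal$ is not isotrivial and that $\omega_{s_0}$ is a $\Delta$-eigenform for some point $s_0$. The monodromy group of $\Acal$ is Zariski dense in $\Sp_4$ by \cite[\S5, Theorem 1]{And92}. By strong approximation \cite{MVW84}, it surjects onto $\Sp_4(\F_m)$ for every large prime $m$.

Choose a non-constant rational function $x$ on the smooth completion $\overline S$ whose zeros are simple, lie in $S$, and include $s_0$. Let $e$ be its degree, and remove its poles from $S$. Fix a number field $K\ni\sqrt\Delta$ over which all these data, including the zeros of $x$, are defined. We have to prove the finiteness of
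\[
\Ecal=\{s\in S(\Qbar): x(s)\ne0\text{ and }\omega_s\text{ is a $\Delta$-eigenform}\}.
\]
For $s\in\Ecal$ we write
\[
\xi=x(s),\qquad h=h(\xi),\qquad d=[K(s):\Q],
\]
where $h(\cdot)$ is the absolute logarithmic Weil height. We define $D$, $f$ and $v$ as above, and choose the sign of $v$ so that
\begin{equation}\label{eq:eigen}
v^*\omega_s=f\sqrt\Delta\;\omega_s.
\end{equation}
This determines $v$, which is therefore defined over $K(s)$. We write $f_0$ and $v_0$ for the corresponding objects at $s_0$. From now on, constants may depend on $\Acal$, $S$, $\omega$, $\Delta$, $s_0$, $x$ and $K$, but not on $s$ or on the auxiliary prime $m$.

\section{Structure of the endomorphisms}

Let $H$ be a symplectic space of dimension four over a field of characteristic different from $2$, and let $V(H)$ be the space of its self-adjoint endomorphisms of trace zero. In a symplectic basis these are the matrices
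\[
u=\begin{pmatrix}X&bJ\\ cJ&X^t\end{pmatrix},\qquad \tr X=0,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Thus $V(H)$ has dimension five, and $u^2$ is the scalar $q(u)=-\det X-bc$. The quadratic form $q$ is non-degenerate, and polarizing gives
\begin{equation}\label{eq:anticomm}
uu'+u'u=\tfrac12\tr(uu')\qquad(u,u'\in V(H)).
\end{equation}

\begin{lemma}\label{lem:density}
Let $m$ be a sufficiently large prime, let $u,u_0\in V(\F_m^4)$ satisfy $q(u)q(u_0)\neq0$, and let $c\in\F_m$. The proportion of $g\in\Sp_4(\F_m)$ such that $\frac12\tr(gug^{-1}u_0)=c$ lies between $1/(2m)$ and $2/m$.
\end{lemma}

\begin{proof}
Over $\overline\F_m$, the points of the quadric $q=q(u)$ correspond to ordered decompositions into two orthogonal symplectic planes. The quadric is thus homogeneous under $\Sp_4$, with connected stabilizer $\SL_2\times\SL_2$. By Lang's theorem, $\Sp_4(\F_m)$ acts transitively on its $\F_m$-points, of which there are $m^4+O(m^2)$. The given hyperplane section is a level set of a non-degenerate quadratic form in four variables, so it has $m^3+O(m^2)$ points.
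\end{proof}

\begin{lemma}\label{lem:centralizer}
Let $s\in\Ecal$, $\Ocal=\End(\Acal_s)$ and $\Lambda=H_1(\Acal_s(\C),\Z)$. The lattice $\End_\Ocal(\Lambda)$ has rank $8$, and its discriminant for the form $\tr(XX')$ is $\pm D^4$.
\end{lemma}

\begin{proof}
Write $\Ocal=\Z[\tau]$ and let $\ell$ be a prime. Since $\tau$ is self-adjoint, the form $\langle\tau\lambda,\lambda'\rangle$ on $\Lambda$ is alternating. Hence, for every $a\in\overline\F_\ell$, the operator $\tau-a$ on $\Lambda\otimes\overline\F_\ell$ has even rank. This rank is not zero, for otherwise $(\tau-b)/\ell$ would be an endomorphism of $\Acal_s$ for some integer $b$. So $\Lambda/\mathfrak p\Lambda$ has dimension at most two over $\Ocal/\mathfrak p$ for every maximal ideal $\mathfrak p$. By Nakayama's lemma $\Lambda\otimes\Z_\ell$ is generated by two elements over $\Ocal\otimes\Z_\ell$, and by comparing ranks it is free. Therefore $\End_\Ocal(\Lambda)\otimes\Z_\ell\cong\Mat_2(\Ocal\otimes\Z_\ell)$, whose trace form has discriminant $D^4$ up to a unit.
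\end{proof}

\section{The trace congruence}

The letter $p$ denotes a prime or $\infty$, and $\C_\infty=\C$. By an \emph{embedding above $p$} we mean an embedding $\sigma$ of a number field into $\C_p$, and we write $|\sigma\alpha|$ for $|\sigma\alpha|_p$. For $s\in\Ecal$, the field $K(s)$ has $d$ embeddings above each $p$, and
\begin{equation}\label{eq:height}
h=\frac1d\sum_\sigma\log^+|\sigma\xi|^{-1}.
\end{equation}

Fix a finite set $\Sigma$ of places of $\Q$, containing $\infty$, with the following properties. Away from $\Sigma$, the curve $\overline S$ has a smooth projective model on which $x$ is finite, and \'etale above $0$. Moreover, the polarized abelian scheme $\Acal$ and the nowhere vanishing form $\omega$ extend to an open set of this model containing the locus $x=0$.

Choose radii $0<\rho_p\le1$, with $\rho_p=1$ for $p\notin\Sigma$, such that, for every embedding of $K$ above $p$, the analytic set $\{|x|<\rho_p\}$ of $\overline S$ lies in $S$ and is the disjoint union of $e$ discs on which $x$ is a coordinate. For $r\le\rho_p$, let $U(r)$ be the component of $\{|x|<r\}$ containing $s_0$.

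\begin{defn}
An embedding $\sigma$ of $K(s)$ above $p$ is \emph{close} if $\sigma s\in U(\rho_p)$. The \emph{weight} of a set $\mathcal V$ of close embeddings is
\[
\wt(\mathcal V)=\frac1d\sum_{\sigma\in\mathcal V}\log|\sigma\xi|^{-1}.
\]
\end{defn}

Let $\sigma$ be close and lie above $p\notin\Sigma$. Let $R$ be the ring of integers of the completion of $\sigma K(s)$. The $R$-points $s$ and $s_0$ agree modulo $\sigma\xi$, so they define the same polarized abelian scheme $\overline A$ over $R/(\sigma\xi)$, and the same form $\overline\omega$ on it. The endomorphisms $v$ and $v_0$ extend to the respective abelian schemes over $R$, and so both act on $\overline A$. We put
\[
t_\sigma=\tfrac12\tr(vv_0),\qquad N_\sigma=2ff_0\Delta-t_\sigma,
\]
where the trace is that of an endomorphism of the closed fibre of $\overline A$.

\begin{prop}\label{prop:congruence}
The number $N_\sigma$ is an integer, and
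\[
0\le N_\sigma\le4ff_0\Delta,\qquad |N_\sigma|_p\le|\sigma\xi|.
\]
\end{prop}

\begin{proof}
On a rational Tate module of the closed fibre, $v$ and $v_0$ are self-adjoint of trace zero. By \eqref{eq:anticomm}, the endomorphism $vv_0+v_0v$ of the closed fibre equals the rational number $t_\sigma$, which is therefore an integer. The Rosati form is positive definite, so the Cauchy--Schwarz inequality gives
\[
|t_\sigma|\le\tfrac12\sqrt{\tr(v^2)\tr(v_0^2)}=2ff_0\Delta.
\]
By rigidity, an endomorphism of an abelian scheme over a local Artinian ring is determined by its restriction to the closed fibre. So $vv_0+v_0v=t_\sigma$ holds on $\overline A$. Applying this identity to $\overline\omega$ and using \eqref{eq:eigen} at $s$ and at $s_0$, we find $N_\sigma\overline\omega=0$. As $\overline\omega$ is part of a basis of the module of invariant differentials, $N_\sigma$ vanishes in $R/(\sigma\xi)$.
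\end{proof}

\begin{remark}\label{rem:delta}
If $s$ and $s_0$ had different values of $\Delta$, the product of the two eigenvalues would be irrational. We would have to replace $N_\sigma$ by its norm, of size $O(D)$ instead of $O(\sqrt D)$, and this is too large for the argument of Sections \ref{sec:height} and \ref{sec:disc}.
\end{remark}

\section{Distribution of the traces}

Let $m$ be an odd prime. Suppose we are given radii $0<r_p\le\rho_p$ such that, for every embedding of $K$ above $p$, the finite \'etale group $\Acal[m]$ is constant over $U(r_p)$. We say that an embedding $\sigma$ of $K(s)$ is \emph{$m$-close} if $\sigma s\in U(r_p)$. Since the disc is connected, we then have a canonical isomorphism $g_\sigma$ from the $m$-torsion of the fibre at $\sigma s$ to that of the fibre at $\sigma s_0$. We set
\[
t_{\sigma,m}=\tfrac12\tr(g_\sigma vg_\sigma^{-1}v_0)\in\F_m.
\]
If $p\notin\Sigma\cup\{m\}$, then $\Acal[m]$ is \'etale over the integral model and $g_\sigma$ is the composite of the two reduction isomorphisms. In this case
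\begin{equation}\label{eq:compatible}
t_{\sigma,m}\equiv t_\sigma\pmod m.
\end{equation}

\begin{prop}\label{prop:distribution}
There is a constant $\kappa\ge1$ such that, for every sufficiently large prime $m$, there are radii $r_p$ as above with the following properties:
\begin{enumerate}
\item $\sum_p\log r_p^{-1}\le m^\kappa$;
\item for every $s\in\Ecal$ with $m\nmid f$ and every $c\in\F_m$, the weight $W(m,c)$ of the set of $m$-close embeddings with $t_{\sigma,m}=c$ satisfies
\[
\frac{h}{2em}-m^\kappa(1+h)^{2/3}\le W(m,c)\le\frac{2h}{em}+m^\kappa(1+h)^{2/3}.
\]
\end{enumerate}
\end{prop}

This is a form of the decomposition theorem of Weil, Sprind\v zuk and Bombieri (see \cite{Bom83}) on the cover of level $m$. Since the dependence on $m$ matters, we give a complete proof.

Let $S_m$ be an irreducible component, over $\Qbar$, of the scheme of bases of $\Acal[m]$. For large $m$ it is an \'etale Galois cover of $S$ with group $\Sp_4(\F_m)$. On $S_m$ the function $x$ has degree $n=e\,|\Sp_4(\F_m)|$, and it has $n$ simple zeros $y_1,\dots,y_n$. They are defined, together with $S_m$, over the field $K_m$ generated over $K$ by the $m$-torsion of the fibres at the zeros of $x$. This field has degree $m^{O(1)}$.

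\begin{lemma}\label{lem:model}
There is a function $\theta$ on $S_m$, defined over $K_m$, such that:
\begin{enumerate}
\item $\theta$ takes distinct finite values $\alpha_1,\dots,\alpha_n$ at $y_1,\dots,y_n$;
\item the irreducible polynomial $P(X,Y)$ with $P(x,\theta)=0$ has degree $n$ in $Y$, and its degree in $X$ and its projective height are at most $m^{O(1)}$;
\item there are $B_p\ge1$ with $\sum_p\log B_p\le m^{O(1)}$ such that, if $\theta_i\in K_m[[X]]$ is the expansion of $\theta$ at $y_i$ and $0\le j<n$, the coefficient of $X^l$ in $\theta_i^j$ has absolute value at most $B_p^{\,l+n}$ under every embedding above $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a locally closed projective embedding over $K$ of the fourth fibre power of $\Acal$, which contains $S_m$. The points of $S_m$ are torsion, so the comparison between Weil and canonical heights in families \cite[Theorem A]{Sil83} gives
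\begin{equation}\label{eq:torsion}
h(y)\ll1+h(x(y))\qquad(y\in S_m(\Qbar)),
\end{equation}
uniformly in $m$. Letting $h(x(y))$ tend to infinity, we see that $S_m$ has projective degree $O(n)$.

Choose linear forms $L_1,L_2$ with integer coefficients of size $O(n^2)$ such that $L_2$ vanishes at no $y_i$ and $\theta=L_1/L_2$ separates the $y_i$. Then $x$ and $\theta$ generate the function field, $\deg_YP=n$, and $a=\deg_XP=O(n)$. By \eqref{eq:torsion}, we can find $2an+1$ points on the curve $P=0$ whose first coordinates are distinct integers of size $O(n^2)$ and whose second coordinates have height $O(\log m)$. By B\'ezout's theorem, $P$ is, up to a scalar, the only polynomial of bidegree at most $(a,n)$ vanishing at these points. Cramer's rule now bounds its height by $m^{O(1)}$.

The $\alpha_i$ are simple roots of $P(0,Y)$. Hence $Z=\theta_i-\alpha_i$ satisfies an equation
\[
Z=\sum_{(\mu,\nu)\ne(0,0),(0,1)}c_{\mu\nu}X^\mu Z^\nu,
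\]
with $m^{O(1)}$ non-zero coefficients $c_{\mu\nu}\in K_m$, each of height $m^{O(1)}$. By induction, the coefficient of $X^l$ in $Z$ is a universal polynomial in the $c_{\mu\nu}$, of degree at most $2l-1$, with non-negative integer coefficients. The sum of these coefficients is at most $C^l$ for an absolute constant $C$, because the equation with all $c_{\mu\nu}=1$ has a solution holomorphic at $0$. Let $C_p$ be the maximum of $1$ and of the absolute values of all the $\alpha_i$ and $c_{\mu\nu}$, over all $i$ and all embeddings above $p$. Since $K_m$ has degree $m^{O(1)}$, we have $\sum_p\log C_p\le m^{O(1)}$. We can take $B_p=C_p^2$ for finite $p$, and $B_\infty=2CC_\infty^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distribution}]
Put $r_p=\min\{\rho_p,1/B_p\}$ for finite $p$, and $r_\infty=\min\{\rho_\infty,1/(2B_\infty)\}$. Then (1) holds. Under any embedding above $p$, the series $\theta_i$ converges for $|X|<r_p$, and so defines an analytic section of $x$ through $y_i$. Over this disc $x$ is \'etale of degree $n$. Hence the $n$ sections are disjoint and fill up the preimage of the disc. In particular $\Acal[m]$ has a basis over $U(r_p)$, and is constant there.

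Let $s\in\Ecal$, choose $y\in S_m$ above $s$, and let $L=K_m(y)$. Let $\mathcal V_i$ be the set of embeddings $\sigma$ of $L$ such that $|\sigma\xi|<r_p$ and $\sigma y$ lies on the section through $\sigma y_i$. Put
\[
W_i=\frac1{[L:\Q]}\sum_{\sigma\in\mathcal V_i}\log|\sigma\xi|^{-1}.
\]
By \eqref{eq:height} and (1),
\begin{equation}\label{eq:total}
h-m^{O(1)}\le W_1+\dots+W_n\le h.
\end{equation}
We claim that
\begin{equation}\label{eq:upper}
W_i\le\frac hn+m^{O(1)}(1+h)^{2/3}.
\end{equation}

We may assume that $\mathcal V_i$ is not empty. Then $\eta=\theta(y)$ is finite, and $P(\xi,\eta)=0$ gives $h(\eta)\le m^{O(1)}(1+h)$. Let $N=\lceil(1+h)^{1/3}\rceil$ and $T=n(N+1)-1$. There is a non-zero $Q\in K_m[X,Y]$ with
\[
\deg_XQ\le N,\qquad\deg_YQ<n,\qquad Q(X,\theta_i(X))\equiv0\pmod{X^T},
\]
since these are $T$ linear conditions on $T+1$ unknowns. The entries of the system are bounded by $B_p^{T+n}$. Solving it by minors, we can bound the coefficients of $Q$ under the embeddings above $p$ by numbers $Q_p\ge1$ with $\sum_p\log Q_p\le N^2m^{O(1)}$.

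Suppose first that $Q(\xi,\eta)=0$. Then $\xi$ is a root of the resultant of $P$ and $Q$ with respect to $Y$. This is non-zero, because $P$ is irreducible and $\deg_YQ<n$. Hence $h\le N^2m^{O(1)}$, and \eqref{eq:upper} follows from $W_i\le h$.

Suppose now that $\beta=Q(\xi,\eta)\neq0$. For $\sigma\in\mathcal V_i$ we compute $\sigma\beta$ from the series $Q(X,\theta_i(X))$, and for the other embeddings we use the triangle inequality. We obtain
\[
|\sigma\beta|\le
\begin{cases}
Q_p\,B_p^{T+n}\,|\sigma\xi|^T&\text{if }\sigma\in\mathcal V_i,\\
Q_p\max\{1,|\sigma\xi|\}^N\max\{1,|\sigma\eta|\}^n&\text{otherwise},
\end{cases}
\]
with an extra factor $2(T+1)$ when $p=\infty$. The product formula gives
\[
TW_i\le Nh+n\,h(\eta)+N^2m^{O(1)}.
\]
Dividing by $T\ge nN$ proves \eqref{eq:upper}.

From \eqref{eq:total} and \eqref{eq:upper} we deduce
\begin{equation}\label{eq:each}
\Bigl|W_i-\frac hn\Bigr|\le m^{O(1)}(1+h)^{2/3}\qquad(1\le i\le n).
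\end{equation}
For each of the $n/e$ points $y_i$ above $s_0$, let $g_i:\Acal_s[m]\to\Acal_{s_0}[m]$ be the isomorphism taking the basis $y$ to the basis $y_i$. The Weil pairings of the basis vectors are constant on $S_m$, so the $g_i$ are exactly the symplectic isomorphisms. An embedding $\sigma$ of $L$ restricts to an $m$-close embedding of $K(s)$ if and only if it lies in $\mathcal V_i$ for one of these $i$, and then $t_{\sigma,m}=\frac12\tr(g_ivg_i^{-1}v_0)$. So $W(m,c)$ is the sum of the $W_i$ for which this trace equals $c$. We may assume that $m\nmid f_0\Delta$. If moreover $m\nmid f$, Lemma \ref{lem:density} shows that the number of such $i$ lies between $n/(2em)$ and $2n/(em)$. Summing \eqref{eq:each} gives (2).
\end{proof}

\section{A bound for the height}\label{sec:height}

\begin{prop}\label{prop:height}
There are constants $c_1\ge1$ and $\delta>0$ such that, for every $s\in\Ecal$,
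\[
h\ll d^{c_1}+f^{1-\delta}.
\]
\end{prop}

\begin{proof}
Put $c_1=9\kappa+9$, $\varepsilon=1/(2c_1)$ and
\[
M=\max\{d,f^\varepsilon,M_0\},
\]
where $M_0$ is a large constant. If $h\le M^{c_1}$, then $h\ll d^{c_1}+f^{1/2}$. We may therefore assume that $h>M^{c_1}$. Then, for every prime $m\le2M^3$,
\begin{equation}\label{eq:error}
m^\kappa(1+h)^{2/3}\ll h/M^3.
\end{equation}
Here and below the implied constants do not depend on $M_0$. Notice also that at most $1/\varepsilon$ primes $m\ge M$ divide $f$.

We first bound the weight of the embeddings about which Proposition \ref{prop:congruence} says nothing. Choose a prime $m'\in[M^3,2M^3]$ not dividing $f$. Divide the close embeddings into $m'+1$ classes: one class consists of those which are not $m'$-close, and the others are given by the values of $t_{\sigma,m'}$. By the two parts of Proposition \ref{prop:distribution} and by \eqref{eq:error}, every class has weight $O(h/M^3)$. In particular, so does every single close embedding. Since $d\le M$, for each $p$ we get
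\begin{equation}\label{eq:oneprime}
\wt\{\sigma\text{ close and above }p\}\ll h/M^2.
\end{equation}
By \eqref{eq:compatible}, the close embeddings above the primes $p\notin\Sigma\cup\{m'\}$ with $N_\sigma=0$ lie in at most two classes. Hence the set $\mathcal B$ of close embeddings which lie above $\Sigma$ or have $N_\sigma=0$ satisfies
\begin{equation}\label{eq:bad}
\wt(\mathcal B)\ll h/M^2.
\end{equation}

Now let $m\in[M,2M]$ be a prime not dividing $f$. Let $\mathcal W_m$ be the set of close embeddings $\sigma\notin\mathcal B$, not above $m$, such that $m\mid N_\sigma$. Apply Proposition \ref{prop:distribution} with $c=2ff_0\Delta$. Together with \eqref{eq:compatible}, \eqref{eq:error}, \eqref{eq:oneprime} and \eqref{eq:bad}, it gives
\[
\wt(\mathcal W_m)\ge\frac{h}{4eM}-O\Bigl(\frac h{M^2}\Bigr)\gg\frac hM,
\]
provided that $M_0$ is large enough. There are $\gg M/\log M$ such primes $m$. For $\sigma\notin\mathcal B$ we have $0<N_\sigma\le4ff_0\Delta$, so $\sigma$ belongs to at most $\log(4ff_0\Delta)/\log M$ of the sets $\mathcal W_m$. Their union $\mathcal W$ therefore satisfies
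\begin{equation}\label{eq:lower}
\wt(\mathcal W)\gg\frac{h}{\log(2f)}.
\end{equation}

On the other hand, let $\sigma\in\mathcal W_m$ lie above $p$, and let $p^a$ be the exact power of $p$ dividing $N_\sigma$. As $p\ne m$, the product $p^am$ divides $N_\sigma$. By Proposition \ref{prop:congruence},
\[
|\sigma\xi|^{-1}\le p^a\le X:=4ff_0\Delta/M.
\]
So the embeddings of $\mathcal W$ above $p$ contribute to the weight at most the logarithm of the largest power of $p$ not exceeding $X$. Summing over $p$ and using Chebyshev's estimate, we get $\wt(\mathcal W)\ll X$. Comparison with \eqref{eq:lower} gives
\[
h\ll\frac{f\log(2f)}M\ll f^{1-\varepsilon/2}.\qedhere
\]
\end{proof}

\section{A bound for the discriminant}\label{sec:disc}

We write $h_F$ for the stable Faltings height. A period of a complex abelian variety is \emph{essential} if it does not lie in the tangent space of a proper abelian subvariety.

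\begin{thm}[{\cite[Th\'eor\`emes 1.1 and 1.2]{GR14}}]\label{thm:GR}
Let $(B,\mathcal L)$ be a polarized abelian variety of dimension $g$ over a number field of degree $d$ contained in $\C$, and let $\|\cdot\|_{\mathcal L}$ be the norm given by the Riemann form.
\begin{enumerate}
\item If $\mathcal L$ is principal, every non-zero period $\gamma$ satisfies $\|\gamma\|_{\mathcal L}^{-2}\ll_g d\max\{1,h_F(B)\}$.
\item Every essential period $\gamma$ satisfies
\[
\frac{(\deg_{\mathcal L}B)^{1/g}}{\|\gamma\|^2_{\mathcal L}}\ll_g d\max\{1,h_F(B),\log\deg_{\mathcal L}B\}.
\]
\end{enumerate}
\end{thm}

We cannot afford to lose a power of $h$ when $s$ is near the boundary of $\Atwo$. To avoid this, we weight the polarization according to a reduced basis of periods, as is done in \cite[\S7]{GR14} and \cite{OAIa}.

\begin{prop}\label{prop:disc}
For every $s\in\Ecal$ we have $f\ll d^2(1+h)$.
\end{prop}

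\begin{proof}
Write $A=\Acal_s$, and let $\Ocal$ and $\Lambda$ be as in Lemma \ref{lem:centralizer}. We have $h_F(A)\ll1+h$, by the comparison of the Faltings and theta heights \cite{Paz12}. Let $\gamma_1,\dots,\gamma_4$ be a Minkowski-reduced basis of $\Lambda$ for the norm $\|\cdot\|$ of the principal polarization, and let $R=\max_j\|\gamma_j\|^2$. Since $\Lambda$ has covolume one, Theorem \ref{thm:GR}(1) gives
\[
1\ll R\ll\bigl(d(1+h)\bigr)^3.
\]

We identify $H_1(A^4,\Z)=\Lambda^4$ with $\End_\Z(\Lambda)$ through $X\mapsto(X\gamma_j)_j$. Write $v\gamma_j=\sum_ib_{ij}\gamma_i$, and let $B$ be the identity component of
\[
\Bigl\{(a_1,\dots,a_4)\in A^4: va_j=\sum_ib_{ij}a_i\text{ for all }j\Bigr\}.
\]
It is defined over $K(s)$, and $H_1(B,\Z)=\End_\Ocal(\Lambda)$. In particular $\dim B=4$.

The period $\gamma=(\gamma_1,\dots,\gamma_4)$, which corresponds to the identity of $\Lambda$, is essential in $B$. Otherwise, by Poincar\'e reducibility, some homomorphism $(\beta_1,\dots,\beta_4):A^4\to A$ would kill $\gamma$ without vanishing on $B$. But the $\beta_j$ lie in $\Ocal$, so $\sum\beta_j\gamma_j=0$ implies $\sum\beta_jX\gamma_j=0$ for every $X\in\End_\Ocal(\Lambda)$.

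Let $\mathcal L$ be the product polarization of $A^4$ whose $j$-th factor is $\lceil R/\|\gamma_j\|^2\rceil$ times the principal one. A reduced basis is orthogonal up to bounded distortion. Hence
\[
\|X\|_{\mathcal L}^2\asymp R\sum_j\frac{\|X\gamma_j\|^2}{\|\gamma_j\|^2}\asymp R\tr(XX^*),
\]
where $X^*$ is the adjoint of $X$ for $\|\cdot\|$. In particular $\|\gamma\|^2_{\mathcal L}\asymp R$. Since $v^*=v$ for this adjoint, the involution $X\mapsto X^*$ preserves $\End_\Ocal(\Lambda)\otimes\R$. The forms $\tr(XX')$ and $\tr(XX'^*)$ thus have the same discriminant on $\End_\Ocal(\Lambda)$, up to sign. The degree of $B$ is $4!$ times the covolume of its period lattice, so Lemma \ref{lem:centralizer} gives
\[
\deg_{\mathcal L}B\asymp R^4D^2.
\]

Finally, if $B'$ is the complement of $B$ for $\mathcal L$, the isogeny $B\times B'\to A^4$ has degree at most $(\deg_{\mathcal L}B)^2$. As $h_F(B')$ is bounded below, we get
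\[
h_F(B)\le4h_F(A)+\log\deg_{\mathcal L}B+O(1).
\]
Theorem \ref{thm:GR}(2) now yields
\[
f\le\sqrt D\ll d\,(1+h+\log d+\log f).
\]
Since $\log f\ll\sqrt f$, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:orbits}
There is a constant $c_2$ such that $f+h\ll d^{c_2}$ for every $s\in\Ecal$.
\end{corollary}

\begin{proof}
By Propositions \ref{prop:height} and \ref{prop:disc}, we have $f\ll d^{c_1+2}+d^2f^{1-\delta}$. So $f\ll d^{c_1+2}+d^{2/\delta}$, and Proposition \ref{prop:height} then bounds $h$.
\end{proof}

\section{Proof of Theorem \ref{thm:eigen}}

By Corollary \ref{cor:orbits} and Northcott's theorem, it is enough to bound $d$ on $\Ecal$.

Cover $S(\C)$ by finitely many open sets $\Omega$, each of which is a relatively compact disc or a small sector at a point of $\overline S\setminus S$. On each $\Omega$, choose a flat basis of the integral homology of the fibres, and let $\Pi(z)\in\C^4\setminus\{0\}$ be the row vector of the periods of $\omega_z$. The Gauss--Manin connection has regular singularities and quasi-unipotent local monodromy, so $\Pi$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$.

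\begin{lemma}\label{lem:monodromy}
No non-zero polynomial vanishes on $\Pi(\Omega)$.
\end{lemma}

\begin{proof}
By analytic continuation, such a polynomial would vanish at $\Pi(z)g$ for every $g$ in the monodromy group, and hence for every $g\in\Sp_4(\C)$. But $\Sp_4(\C)$ is transitive on the non-zero vectors.
\end{proof}

For $z\in\Omega$, the real plane $\{\lambda\in\R^4:\Pi(z)\lambda=0\}$ is the kernel of $\omega_z$ on the tangent space of $\Acal_z$. It is a complex line, so the symplectic form is non-degenerate on it. Let $u(z)\in\Mat_4(\R)$ act as $-\sqrt\Delta$ on this plane and as $\sqrt\Delta$ on its symplectic complement. The map $u$ is definable, and
\begin{equation}\label{eq:u}
u(z)^2=\Delta,\qquad\tr u(z)=0,\qquad\Pi(z)u(z)=\sqrt\Delta\;\Pi(z).
\end{equation}

\begin{lemma}\label{lem:transcendental}
The fibres of $u$ are finite of bounded cardinality, and $u(\Omega)$ contains no semialgebraic curve.
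\end{lemma}

\begin{proof}
On a fibre of $u$, the vector $\Pi(z)$ lies in a fixed plane of $\C^4$. By Lemma \ref{lem:monodromy} the fibre is discrete, and the first claim follows from o-minimality.

Suppose that $u(\Omega)$ contains a semialgebraic curve. Its complex Zariski closure has dimension one and consists of matrices of square $\Delta$ and trace zero. For each of these matrices, the row eigenvectors of eigenvalue $\sqrt\Delta$ form a plane. The union of these planes has dimension at most three, so some non-zero polynomial vanishes on it. By \eqref{eq:u}, this polynomial vanishes at $\Pi(z)$ for uncountably many $z\in\Omega$, and hence for all of them. This contradicts Lemma \ref{lem:monodromy}.
\end{proof}

Let $s\in\Ecal$. Its conjugates over $K$ lie in $\Ecal$ and have the same $f$, $h$ and $d$. One of the sets $\Omega$ contains $\gg d$ of them. For such a conjugate $s'$, equation \eqref{eq:eigen} shows that $f\,u(s')$ is the matrix of the endomorphism $v$ at $s'$, so it has integer entries.

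We bound these entries. The operator norm of $v$ for the Riemann form is $\sqrt D$. On a relatively compact disc, the Gram matrix of the flat basis and its inverse are bounded. On a sector with algebraic local parameter $w$, they are bounded by a fixed power of $\log|w|^{-1}$, by the norm estimates of \cite{Sch73}. Liouville's inequality gives $\log|w(s')|^{-1}\ll d(1+h)$. By Corollary \ref{cor:orbits}, the numerators and denominators of the entries of $u(s')$ are therefore $O(d^{c_3})$, for a constant $c_3$.

By Lemma \ref{lem:transcendental}, the definable set $u(\Omega)$ contains $\gg d$ rational points of multiplicative height $O(d^{c_3})$, and it contains no semialgebraic curve. The theorem of Pila and Wilkie \cite{PW06} says that such a set has $O_\epsilon(H^\epsilon)$ rational points of multiplicative height at most $H$, for every $\epsilon>0$. Taking $\epsilon=1/(2c_3)$, we obtain $d\ll d^{1/2}$. So $d$ is bounded, which proves Theorem \ref{thm:eigen}, and with it Theorem \ref{thm:periods}. \qed

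\section{An application to hyperelliptic integrals}\label{sec:application}

Let $C$ be a curve of genus two and let $\omega\ne0$ be a holomorphic differential on it. The integral $\int\omega$ is said to be \emph{reducible} if $\omega$ is the pull-back of a differential under a map from $C$ to an elliptic curve. Classical examples are due to Legendre and Jacobi: on the curve $Y^2=G(X^2)$, with $G$ cubic, the substitution $U=X^2$ reduces $\int X\,dX/Y$. By the universal property of the Jacobian, $\int\omega$ is reducible if and only if $\omega$ is a $1$-eigenform. Theorem \ref{thm:eigen} thus gives the following.

\begin{corollary}\label{cor:reduction}
Let $\mathcal C\to S$ be a smooth family of curves of genus two over a curve, defined over $\Qbar$, whose geometric generic Jacobian has endomorphism ring $\Z$. Let $\omega$ be a non-zero relative holomorphic differential defined over $\Qbar$. Then $\int\omega_s$ is reducible for only finitely many $s\in S(\C)$.
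\end{corollary}

No bound is imposed on the degree of the map to the elliptic curve. We spell out our results for an explicit family.

\begin{corollary}
Let $G\in\Qbar[X]$ be a square-free polynomial of degree four, and let $C_t$ be the smooth projective curve with affine equation $Y^2=(X-t)G(X)$, where $G(t)\ne0$. Let $a_0,\dots,a_3\in\Qbar[t]$ be not all zero, and put
\[
\omega_t=\frac{a_0(t)+a_1(t)X+a_2(t)X^2+a_3(t)X^3}{\sqrt{(X-t)G(X)}}\,dX.
\]
\begin{enumerate}
\item For all but finitely many $t\in\Qbar$, the integral of $\omega_t$ along every cycle which is not homologous to zero on $C_t$ is transcendental.
\item If $a_2=a_3=0$, then $\int\omega_t$ is reducible for only finitely many $t\in\C$.
\end{enumerate}
\end{corollary}

\begin{proof}
The monodromy of the family is Zariski dense in $\Sp_4$ by \cite[Theorem 10.1.16]{KS99}, so its geometric generic Jacobian has endomorphism ring $\Z$. The differentials $X^j\,dX/Y$ with $0\le j\le3$ are of the second kind and form a basis of $H^1_{\dR}(C_t)$. Those with $j\le1$ are holomorphic. The two claims follow from Theorem \ref{thm:periods} with $k=\Q$ and from Corollary \ref{cor:reduction}.
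\end{proof}

\begin{remark}
By \cite{Iza98}, the curve $C_t$ carries \emph{some} reducible integral for a dense set of $t\in\C$. The finiteness in (2) is due to the differential being prescribed.
\end{remark}

\begin{thebibliography}{MVW84}

\bibitem[And92]{And92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[Bom83]{Bom83} E.~Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem[CT13]{CT13} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem[CW02]{CW02} P.~B.~Cohen and G.~W\"ustholz, \emph{Application of the Andr\'e--Oort conjecture to some questions in transcendence}, in: A panorama of number theory or the view from Baker's garden, Cambridge Univ. Press, 2002, 89--106.

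\bibitem[DO21]{DO21} C.~Daw and M.~Orr, \emph{Unlikely intersections with $E\times\mathrm{CM}$ curves in $\mathcal A_2$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 1705--1745.

\bibitem[DO22]{DO22} C.~Daw and M.~Orr, \emph{Quantitative reduction theory and unlikely intersections}, Int. Math. Res. Not. (2022), no.~20, 16138--16195.

\bibitem[DOP25]{DOP25} C.~Daw, M.~Orr and G.~Papas, \emph{Some new cases of Zilber--Pink in $Y(1)^3$}, preprint, 2025.

\bibitem[EY03]{EY03} B.~Edixhoven and A.~Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. \textbf{157} (2003), 621--645.

\bibitem[GR14]{GR14} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403.

\bibitem[GZ85]{GZ85} B.~Gross and D.~Zagier, \emph{On singular moduli}, J. Reine Angew. Math. \textbf{355} (1985), 191--220.

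\bibitem[HW22]{HW22} A.~Huber and G.~W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Tracts in Math. 227, Cambridge Univ. Press, 2022.

\bibitem[Iza98]{Iza98} E.~Izadi, \emph{Density and completeness of subvarieties of moduli spaces of curves or abelian varieties}, Math. Ann. \textbf{310} (1998), 221--233.

\bibitem[KS99]{KS99} N.~Katz and P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc. Colloq. Publ. 45, 1999.

\bibitem[MW93]{MW93} D.~Masser and G.~W\"ustholz, \emph{Periods and minimal abelian subvarieties}, Ann. of Math. \textbf{137} (1993), 407--458.

\bibitem[MZ20]{MZ20} D.~Masser and U.~Zannier, \emph{Torsion points, Pell's equation, and integration in elementary terms}, Acta Math. \textbf{225} (2020), 227--312.

\bibitem[MVW84]{MVW84} C.~Matthews, L.~Vaserstein and B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. (3) \textbf{48} (1984), 514--532.

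\bibitem[OAI26a]{OAIa} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal A_2$}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[OAI26b]{OAIb} OpenAI, \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Pap26]{Pap26} G.~Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Paz12]{Paz12} F.~Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France \textbf{140} (2012), 19--49.

\bibitem[PW06]{PW06} J.~Pila and A.~J.~Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem[PZ08]{PZ08} J.~Pila and U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. \textbf{19} (2008), 149--162.

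\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Sil83]{Sil83} J.~H.~Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem[Wol88]{Wol88} J.~Wolfart, \emph{Werte hypergeometrischer Funktionen}, Invent. Math. \textbf{92} (1988), 187--216.

\bibitem[W\"us89]{Wus89} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\end{thebibliography}

\end{document}
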